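# Modularity of Noether–Lefschetz Cycles in Families of Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that the generating series of Noether–Lefschetz cycles of a smooth projective family of surfaces is a Siegel modular form with values in the Chow group of the base. The geometric genus $p_g$ is arbitrary, and the series of genus $n$ lives in codimension $np_g$. The theorem holds in characteristic zero, and in odd characteristic if the fibers have reduced Picard schemes. It carries Kudla's modularity in Chow groups beyond Hodge structures of K3 type, without assuming the Beilinson–Bloch Conjecture. The rational equivalences come from a torus action on a moduli stack of rank two sheaves.

**Kudla Conjecture ▪ Noether–Lefschetz cycles ▪ Chow groups ▪ Donaldson invariants**

**MSC Primary:** 14C25 ▪ **MSC Secondary:** 11F46, 14D20, 14J80

## Introduction

Kudla and Millson [KM] showed that special cycles on orthogonal and unitary locally symmetric spaces of any signature have modular generating series in cohomology. Kudla [Ku1] asked whether modularity holds already in Chow groups. For orthogonal Shimura varieties over $\mathbb Q$ this was proved by Borcherds [Bo], Zhang [Zh], and Bruinier–Raum [BR]. For unitary Shimura varieties of signature $(p,1)$ it was proved by Liu [Liu] and Raum [Ra].

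In all of these results a single lattice vector cuts out a divisor. The rational equivalences are supplied by Borcherds products or by the vanishing of a first Betti number, and automatic convergence then passes to higher genus. When a single vector cuts out a cycle of higher codimension, neither source of relations is available. Kudla [Ku2] obtained modularity in such a setting assuming the Beilinson–Bloch Conjecture, and the survey [GT] lists general signature as a major open problem. In this paper we give a new source of rational equivalences. It applies to the second cohomology of every smooth projective family of surfaces.

Fix an algebraically closed field $k$ of characteristic different from $2$, a smooth connected quasi-projective variety $S$, and a smooth projective morphism $\pi\colon X\to S$ with connected two-dimensional fibers. We assume that the fibers have reduced Picard schemes, which is automatic in characteristic zero. Let $N$ be a finitely generated free group of line bundles on $X$ on which the intersection form of the fibers is nondegenerate. We require that $N$ contain a relatively ample class, and a class $K$ that is numerically equivalent to the canonical class on the fibers.

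For a divisor class $a$ on a fiber, let $a_N\in N^\vee$ be its orthogonal projection. An $n$-tuple of divisor classes has invariants
$$T=\tfrac12\,(a_{i,N}\cdot a_{j,N}-a_i\cdot a_j)_{i,j}\ge 0,\qquad \mu=(a_{i,N})_i\in (N^\vee/N)^n .$$
The tuples with given invariants, taken modulo $N$, form a scheme that is finite over $S$. Its virtual class, recalled in Section 1, gives the Noether–Lefschetz cycle $Z(T,\mu)\in \mathrm{CH}^{np_g}(S)$. We set
$$\Theta^{(n)}_N(\tau)=\sum_{\mu}\sum_{T\ge0}Z(T,\mu)\,\mathbf e(\operatorname{tr}T\tau)\,\mathfrak e_\mu,\qquad \mathbf e(x)=\exp(2\pi i x).$$
Let $\rho_N^{(n)}$ be the Weil representation of genus $n$ attached to the quadratic form $Q(\mu)=\frac12(\mu^2-\mu\cdot K)$ on $N^\vee/N$. Write $b_2$ for the second Betti number of the fibers.

**Theorem A (Modularity).** *For every $n\ge1$ we have*
$$\Theta^{(n)}_N\in \mathrm M^{(n)}_{\kappa}\big(\rho^{(n)}_N\big)\otimes \mathrm{CH}^{np_g}(S),\qquad \kappa=\tfrac12(b_2-\operatorname{rk}N).$$

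**Corollary B.**

1. *For each $n$, the classes $Z(T,\mu)$ span a finite dimensional subspace of $\mathrm{CH}^{np_g}(S)$.*
2. *Let $1\le n\le b_2-\operatorname{rk}N$. If $\operatorname{char}k=p>0$, assume that the Néron–Severi groups of the fibers have no $p$-torsion. Then $c_{p_g}(R^2\pi_*\mathcal O_X)^n$ is a rational linear combination of classes $Z(T,\mu)$ with $T>0$. If it is nonzero, some fiber has Picard number at least $\operatorname{rk}N+n$.*

For K3 surfaces, Theorem A is known from [Bo, Zh, BR] in characteristic zero, see also [MP], and statements like Corollary B drive the arguments of [BKPS, Ma]. For $p_g>1$ we know of earlier unconditional results only in cohomology and over $\mathbb C$, where they come from [KM]; see for example [Gr].

*Remark.* We do not prove Kudla's conjecture on unitary Shimura varieties of signature $(p,q)$ with $q>1$. Theorem A reaches special cycles of that kind only after pullback to the base of a family of surfaces. We also do not allow singular fibers. In particular, the Chow-valued conjecture on moduli of abelian varieties [GT], on which [GGI, Ya] are recent contributions, is not settled here.

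The main ingredient is a structure theorem for Donaldson invariants in families. Let $D_\Delta(z)\in\mathrm{CH}^*(S)$ be the virtual pushforward of a tautological class $z$ from the moduli stack of $H$-stable rank two sheaves with determinant $L$ and discriminant $\Delta$. Let $u$ be the class attached to a section of $\pi$, and let $w$ be a variable that lowers $\Delta$ by $4$. Each connected component $a$ of the relative Néron–Severi scheme gives a wall term $\delta_{a,\Delta}(z)$, which is supported on the corresponding Noether–Lefschetz locus. The definitions are in Sections 3 and 4.

**Theorem C (Wall formula).** *Assume that $\pi$ has a section. Let $H,L,F\in N$ be such that $H$ is ample, $F^2=0$, $F\cdot H>0$, $F\cdot N=\mathbb Z$, and $L\cdot H$, $L\cdot F$ are odd. If $r$ is sufficiently large, then for all $\Delta$ and all insertions $z$,*
$$D_\Delta\big(z\,(u^2-4w)^r\big)=\sum_a\delta_{a,\Delta}\big(z\,(u^2-4w)^r\big).$$
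*The sum is finite and runs over all $a$ for which $\xi=2a-L$ satisfies $\xi\cdot H<0<\xi\cdot F$ and $\xi^2\ge-\Delta$.*

Several ideas in the proof come from the study of a single surface. Göttsche–Zagier [GZ] found that Donaldson invariants with $b_+=1$ simplify at isotropic classes, and that differences between two such classes are given by Jacobi forms. Moore–Witten [MW] explained this by an integral over the $u$-plane. Our moduli stack is a variant of the master spaces of Okonek–Schmitt–Teleman [OST], and its localization formula is a relative form of Mochizuki's formula [Mo]. The evaluation of such formulas by instanton counting is due to Göttsche–Nakajima–Yoshioka [GNY1, GNY2]. In families, Marian–Oprea–Pandharipande [MOP] used localization on Quot schemes to relate Noether–Lefschetz loci of K3 surfaces to tautological classes.

We now outline the proof. Localization expresses $D_\Delta$ as a sum over Hilbert schemes of curves. Those of small virtual dimension contribute classes on $S$ that we cannot compute. The key step, in Section 2, shows that inserting the $r$-th power of a certain discriminant moves the integrand into Chow degree at least $r$. This removes all such contributions. After a twist by a large multiple of $F$, the Hodge index theorem identifies the remaining ones with wall terms. This proves Theorem C in Section 4.

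The left hand side of Theorem C does not depend on $F$. In Section 5 we compare two choices of $F$, which gives infinitely many relations among Noether–Lefschetz cycles. They say that a certain multiple of the generating series is a polynomial in a Hauptmodul. This yields Theorem A for $n=1$. Higher genus follows by Zhang's argument and automatic convergence, as in [BR, Ra].

## 1 Noether–Lefschetz cycles

Chow groups have rational coefficients, extended to $\mathbb C$ when modular forms appear. For a singular scheme $B$ we write $\mathrm{CH}^*(B)$ for the operational Chow ring. By de Jong's theorem, identities in it can be tested on smooth varieties. Virtual classes of quasi-smooth derived stacks are those of [Kh]; virtual pullback commutes with proper pushforward and with base change. The symbol $\mathrm{pr}_*$ denotes pushforward to the base under discussion.

For a $K$-theory class $V$, we write $V(x)$ for its twist by an equivariant weight $x$. Its Euler class is $\mathrm{eu}(V(x))=\sum_i c_i(V)x^{\operatorname{rk}V-i}$. We write $[y^n]$ for the coefficient of $y^n$, and $\operatorname{Res}_x$ for $[x^{-1}]$.

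The invariants of the fibers are $\chi=\chi(\mathcal O)=1-h^1+p_g$, the Euler number $c_2$, and
$$\sigma=\tfrac13(K^2-2c_2)=4\chi-c_2,\qquad b_2=c_2-2+4h^1 .$$

**1.1 Virtual classes.** The Picard schemes of the fibers are reduced, so $h^1$ is constant. Thus $\mathbb O=R^2\pi_*\mathcal O_X$ is a vector bundle of rank $p_g$, and $\mathrm{Pic}^0$ is an abelian scheme that is open and closed in $\mathrm{Pic}_{X/S}$ [Kl].

The derived Picard space has relative tangent complex $(\tau_{\ge1}R\pi_*\mathcal O_X)[1]$. Its quotient by $\mathrm{Pic}^0$ therefore has tangent complex $\mathbb O[-1]$. The underlying scheme $\mathrm{NS}$ is unramified over $S$, and its part with a fixed Hilbert polynomial is finite over $S$. The normal cone $C$ of the fiber power $\mathrm{NS}^n\to S$ embeds in $\mathbb O^{\oplus n}$, and
$$[\mathrm{NS}^n]^{\rm vir}=\{c(\mathbb O)^n\cap s(C)\}_{\dim S-np_g}.\tag{1.1}$$
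Over $\mathbb C$ and for $n=1$, this is the localized top Chern class of the section $a\mapsto a^{0,2}$ of $\mathbb O$.

For a connected component $a$ of $\mathrm{NS}$, let $[a]\in\mathrm{CH}^{p_g}(S)$ be the pushforward of its virtual class, and let $\mathrm{Pic}_a$ be its preimage in $\mathrm{Pic}_{X/S}$. The class $[\mathrm{Pic}_a]^{\rm vir}$ is the flat pullback of the virtual class of $a$.

**1.2 The generating series.** Choose representatives $\mu_i\in N^\vee$. We define $Z(T,\mu)$ as the pushforward of (1.1) from the open and closed part of $\mathrm{NS}^n$ with Gram matrix $T$ and $a_{i,N}=\mu_i$. Translation by $N^n$ and the action of $\mathrm{GL}_n(\mathbb Z)$ preserve (1.1). Hence $Z(T,\mu)$ does not depend on the representatives, and
$$Z({}^t\!gTg,\mu g)=Z(T,\mu)\quad\text{for } g\in \mathrm{GL}_n(\mathbb Z).\tag{1.2}$$
The Hodge index theorem gives $T\ge0$. Since $a^2\equiv a\cdot K\pmod 2$, the form $Q$ is well defined modulo $\mathbb Z$. Moreover $T_{ii}\equiv Q(\mu_i)$ and $2T_{ij}\equiv\mu_i\cdot\mu_j$ modulo $\mathbb Z$.

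By van der Blij's formula [vdB], the signature of $Q$ is $2-\operatorname{rk}N-K^2$ modulo $8$. Noether's formula then gives
$$\operatorname{sign}(Q)\equiv 2\kappa\pmod 4.\tag{1.3}$$
Let $\mathsf T,\mathsf S$ be the standard generators of $\mathrm{Mp}_2(\mathbb Z)$. In $\rho_N=\rho_N^{(1)}$, the element $\mathsf T$ acts by $\operatorname{diag}(\mathbf e(Q(\mu)))$, and $\mathsf S$ acts by a multiple of the Fourier matrix $(\mathbf e(-\mu\cdot\nu))_{\mu,\nu}$.

**Lemma 1.1.** *It suffices to prove Theorem A for $n=1$ under the following assumptions. The map $\pi$ has a section, and there are $\ell,e,H\in N$ with $H$ ample and*
$$\ell^2=1,\quad e^2=e\cdot K=-1,\quad \ell\cdot e=0,\quad e\cdot H=1,\quad (\ell\pm e)\cdot H>0.$$

*Proof.* Pullback along $X\to S$ is injective on Chow groups and compatible with the series. So we may create a section whenever we need one. Blowing up a section replaces $\mathrm{NS}$, $N$, and $K$ by $\mathrm{NS}\times\mathbb Ze$, $N\oplus\mathbb Ze$, and $K+e$. It changes neither $\mathbb O$, nor $Q$, nor $\kappa$, nor the series.

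Let $H_0$ be ample with $H_0^2=d$. Blow up $d$ times, with exceptional classes $e_1,\dots,e_{d-1},e$. Take $\ell=H_0-e_1-\dots-e_{d-1}$. Take $H=jH'-e$, where $H'$ is ample before the last blow-up and $j$ is large. The isotropic classes $\ell\pm e$ pair positively with $H_0$, hence with $H$. ∎

## 2 Integrals over relative Hilbert schemes

**2.1 A universal formula.** Fix a line bundle $L$ on $X$. Let $B$ be a quasi-projective $S$-scheme, let $Y=X\times_SB$, and let $\mathcal A$ be a line bundle on $Y$. With equivariant weights $x$ and $t$, set
$$\mathcal A_1=\mathcal A(x),\qquad \mathcal A_2=L\mathcal A^{-1}(-x),\qquad \alpha=x+c_1(\mathcal A)-\tfrac12c_1(L).$$
Over the relative Hilbert scheme $Y^{[n_1]}\times_BY^{[n_2]}$ we have universal subschemes $Z_1,Z_2$ and sheaves $\mathcal I_i=\mathcal A_i\otimes I_{Z_i}$. Put
$$\mathcal R=\sum_{i\ne j}R\mathcal Hom_\pi(\mathcal A_i,\mathcal A_j),\qquad \mathcal N=\mathcal R-\sum_{i\ne j}R\mathcal Hom_\pi(\mathcal I_i,\mathcal I_j).$$

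For a rank two sheaf $\mathcal E$ with determinant $L$, let $\mathfrak u=\frac14c_1(L)^2-c_2(\mathcal E)$. For $\beta\in\mathrm{CH}^{>0}(X)$, let $\mathfrak u[\beta]=\pi_*(\beta\,\mathfrak u)$. An *insertion* is a polynomial in the classes $\mathfrak u[\beta]$. For a section $o$ of $\pi$ we write $u=\mathfrak u[o]$.

In this section $\mathcal E=\mathcal I_1\oplus\mathcal I_2$, so that $\mathfrak u=\alpha^2-[Z_1]-[Z_2]$. For an insertion $z$ define
$$\langle z\rangle=\sum_{n_1,n_2\ge0}y^{n_1+n_2}\,\mathrm{pr}_*\left(z\cdot\frac{\mathrm{eu}\big(\mathcal A_1(t)^{[n_1]}\big)\,\mathrm{eu}\big(\mathcal A_2(t)^{[n_2]}\big)}{\mathrm{eu}(\mathcal N)}\right)\in\mathrm{CH}^*(B)[x^{\pm1},t][[y]].$$
We extend this linearly to polynomials in $t$ and $y$.

For the affine plane with tangent weights $\epsilon_1,\epsilon_2$ and trivial $L,\mathcal A$, the series $\langle1\rangle$ is defined by localization. It is Nekrasov's partition function of rank two with one matter field. Put $\mathcal F(\epsilon_1,\epsilon_2,x,t,y)=\epsilon_1\epsilon_2\log\langle1\rangle$. It is even in $x$, and homogeneous of degree $2$ if $y$ has degree $3$.

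**Proposition 2.1.** *The function $\mathcal F$ expands as a power series in $\epsilon_1+\epsilon_2$, $\epsilon_1\epsilon_2$, and $y$ over $\mathbb Q[x^{\pm1},t]$. Let $\beta$ be a linear combination of classes in $\mathrm{CH}^{>0}(X)$ with indeterminate coefficients. Then*
$$\langle\exp\mathfrak u[\beta]\rangle=\exp\pi_*\Big(\beta\alpha^2+\mathcal F\big(\epsilon_1,\epsilon_2,\alpha,\,t+\tfrac12c_1(L),\,y\exp(-\beta)\big)\Big),$$
*where now $\epsilon_1,\epsilon_2$ are the Chern roots of the relative tangent bundle $T_\pi$.*

*Proof.* We may assume that $B$ is smooth. Let $n=n_1+n_2$. Pull the quotient of Euler classes back to the closure in $Y^{[n_1]}\times_BY^{[n_2]}\times_BY^n$ of the locus of $n$ distinct ordered points. Let $\Phi_{n_1,n_2}$ be its pushforward to $Y^n$. On this closure $\mathfrak u[\beta]=\pi_*(\beta\alpha^2)-\sum_i\beta_i$, where $\beta_i$ is pulled back from the $i$-th factor. Hence
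$$\langle\exp\mathfrak u[\beta]\rangle=\exp\pi_*(\beta\alpha^2)\sum_{n_1,n_2}\frac{y^n}{n_1!\,n_2!}\,\mathrm{pr}_*\Big(\Phi_{n_1,n_2}\prod_i\exp(-\beta_i)\Big).\tag{2.1}$$

We compute $\Phi_{n_1,n_2}$ by the recursion of Ellingsrud–Göttsche–Lehn [EGL, §§1–3], applied to both Hilbert schemes as in [GNY1, §5]. It rests on two facts.

- The nested Hilbert scheme $Y^{[m,m+1]}$ is $\mathbb P(I_Z)$ over $Y^{[m]}\times_BY$. Powers of the first Chern class of its tautological line bundle $\mathcal L$ push forward to Chern classes of $-I_Z$, up to sign.
- Adding a point changes the class of $I_Z$ by $-\mathcal L\otimes\mathcal O_{\rm diag}$. So $\mathcal N$ and the tautological bundles change by terms built from $\mathcal L$, from bundles on $Y$, and from the ideal sheaves at the new point.

Both facts hold over $B$, and equivariantly. Removing the points one at a time expresses $\Phi_{n_1,n_2}$ as a universal series in the diagonals and in the Chern classes of $T_\pi$, $\mathcal A$, $L$ on the factors. The self-intersection formula for diagonals then gives
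$$\Phi_{n_1,n_2}=\sum_{\mathcal P}\operatorname{diag}_{\mathcal P*}f_{\mathcal P}.$$
Here $\mathcal P$ runs through the partitions of the set of $n$ points. Each $f_{\mathcal P}$ is a universal series over $\mathbb Q[x^{\pm1},t]$ in the Chern classes on the blocks of $\mathcal P$.

Given $\mathcal P$, apply this to a disjoint union of affine planes, one for each block, with independent weights for $T_\pi$, $\mathcal A$, and $L$ on each plane. Restrict to the component of $Y^n$ on which every point lies in the plane of its block. There $\Phi_{n_1,n_2}$ is the product of the corresponding classes for the blocks, and only refinements of $\mathcal P$ contribute to the sum. The class of the diagonal of $\mathcal P$ is a nonzero monomial in the weights. Induction on refinement therefore shows that $f_{\mathcal P}$ is the product of the one-block series $f_{m_1,m_2}$ of its blocks.

By the exponential formula, the sum in (2.1) equals
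$$\exp\pi_*\sum_{m_1+m_2>0}\frac{(y\exp(-\beta))^{m_1+m_2}}{m_1!\,m_2!}\,f_{m_1,m_2}.$$
On a single affine plane $\pi_*$ is division by $\epsilon_1\epsilon_2$. This identifies the last sum with $\mathcal F$, evaluated as stated. ∎

**2.2 The discriminant.** Let $\mathcal F_0$ be the value of $\mathcal F$ at $\epsilon_1=\epsilon_2=0$. Write $\partial=y\,\partial/\partial y$, and set
$$\widetilde U(x,t,y)=x^2-\partial\mathcal F_0,\qquad P(u,t,y)=t^2(u^2-4yt)-u^3+\tfrac92uyt-\tfrac{27}{16}y^2 .$$
The discriminant of the quartic $(\mathsf x^2-u)^2-4y(\mathsf x+t)$ in $\mathsf x$ is $4096\,y^2P$. We have
$$P(u,t,w/t)=t^2\big(u^2-4w+O(t^{-2})\big).\tag{2.2}$$
The next lemma reflects the degeneration of the Seiberg–Witten curve studied in [GNY2]. We derive it from a formula for Segre numbers.

**Lemma 2.2.** *The series $P(\widetilde U(x,t,y),t,y)$ vanishes at $x=\pm t$.*

*Proof.* By evenness it suffices to consider $x=-t$. Put $v=-2t$, $\omega=2y/v^3$, and $f(v,y)=\mathcal F_0(-t,t,y)$.

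Apply Proposition 2.1 to a K3 surface with $L^2=2j-2$ and $\mathcal A=\mathcal O$. Since $\mathrm{eu}(\mathcal O^{[n_1]})=0$ for $n_1>0$, only $n_1=0$ contributes. By Serre duality, $\mathcal N$ is then the sum of $L(2t)^{[n]}$ and its dual. The first summand cancels the numerator. By [MOP], the Segre number $\int s_{2n}(L^{[n]})$ equals $2^n\binom{j+1-2n}{n}$. Therefore
$$\langle1\rangle=G_j:=\sum_{n\ge0}\binom{j+1-2n}{n}\omega^n .$$
Proposition 2.1 gives $G_{j+1}=R\,G_j$ with $\log R=\partial^2f/\partial v^2$. Pascal's rule gives $G_j=G_{j-1}+\omega G_{j-3}$. Hence
$$\omega=R^2(R-1),\qquad \partial R=\frac{R(R-1)}{3R-2}.$$

By homogeneity, $\partial f=v^2g(\omega)$ for a power series $g$, and
$$(2-3\partial)(1-3\partial)\,g=\partial\log R .$$
The operator on the left is invertible on power series. Substitution shows that $g=\frac14(R-1)(3R-1)$ is the solution. With $x_0=-tR$ we obtain
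$$\widetilde U(-t,t,y)=-3x_0^2-4tx_0,\qquad y=4x_0^2(x_0+t).$$
These equations say that $x_0$ is a double root of the quartic above. ∎

Let $J_\pm$ be the ideal of $\mathrm{CH}^*(B)[x^{\pm1},t]$ generated by $t\pm x$ and $\mathrm{CH}^{>0}(B)$.

**Proposition 2.3.** *For every insertion $z$ and every $r\ge0$, all coefficients of the series $\langle z\,P(u,t,y)^r\rangle$ lie in $J_+^r\cap J_-^r$.*

*Proof.* Let $J$ be one of the two ideals. With $\beta$ as in Proposition 2.1, write
$$\log\langle\exp(\mathfrak u[\beta]+\eta u)\rangle=\sum_{j\ge0}U_j\,\eta^j .$$
That proposition shows that $U_1\equiv\widetilde U(x,t,y)$ modulo $\mathrm{CH}^{>0}(B)$. So the coefficients of $P(U_1,t,y)$ lie in $J$ by Lemma 2.2.

For $j\ge2$ we have $[o]^j=o_*(o^*c_2(T_\pi)^{j-1})$. Thus $U_j$ is a multiple of the $(j-1)$-st power of a class of degree $2$, and its coefficients lie in $J^j$. Finally,
$$\langle\exp(\mathfrak u[\beta])\,P^r\rangle=\exp(U_0)\cdot\Big[\exp\Big(\sum_{j\ge2}U_j\frac{d^j}{du^j}\Big)P^r\Big]_{u=U_1}.$$
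A derivative of order $j$ lowers the power of $P$ by at most $j$. Hence all coefficients lie in $J^r$. Every insertion is a linear combination of Taylor coefficients of $\exp\mathfrak u[\beta]$ for suitable $\beta$. ∎

**2.3 The limit of large mass.** Substitute $y=w/t$ and let $t\to\infty$. This turns $\langle z\rangle$ into the series $\langle z\rangle^\circ$ in $w$ defined without the two Euler classes in the numerator. Proposition 2.1 holds for it with the limit
$$\mathcal F^\circ=\mathcal F_0^\circ+(\epsilon_1+\epsilon_2)\mathcal F_1+\epsilon_1\epsilon_2\,\mathcal F_2+\tfrac13(\epsilon_1^2+\epsilon_2^2)\,\mathcal F_3+\cdots .$$
Put $U=x^2-w\,\partial_w\mathcal F^\circ_0$, and let primes denote derivatives in $x$. Write $q=\mathbf e(\tau)$ and
$$\theta_{00}=\sum_n q^{n^2/2},\qquad\theta_{01}=\sum_n(-1)^nq^{n^2/2},\qquad\theta_{10}=\sum_n q^{(n+1/2)^2/2},\qquad E_2=1-24q-\cdots .$$

**Theorem 2.4** (Nakajima–Yoshioka [NY1, NY2]; see [GNY1, §4]). *We have $\mathcal F_1=0$. Set $w=1$, and define $q$ by $q^{-1/8}=2x\exp(\mathcal F_0^{\circ\prime\prime}/8)$. Then*
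$$U=\frac{\theta_{00}^4+\theta_{10}^4}{\theta_{00}^2\theta_{10}^2},\qquad U'=\frac2{\theta_{00}\theta_{10}},\qquad x=\frac{2E_2+\theta_{00}^4+\theta_{10}^4}{3\theta_{00}\theta_{10}},$$
$$\exp(2\mathcal F_2)=\frac{U'}{2x},\qquad\exp(8\mathcal F_3)=\frac{U^2-4}{x^4}.$$

We have removed the perturbative terms from the cited formulas and specialized their parameter $\Lambda$ to a square root of $-1$. In this normalization $U=x^2+\frac12x^{-2}+\cdots$.

Jacobi's identity gives $16(U^2-4)=\theta_{01}^8U'^4$. Homogeneity gives $4w\,\partial_wU=2U-xU'$. At $w=1$ it follows that
$$(2x)^{2\chi}\exp(c_2\mathcal F_2+\sigma\mathcal F_3)=U'^{\,2\chi}\theta_{01}^\sigma,\qquad \Gamma:=\tfrac12(w\partial_w)^2\mathcal F^\circ_0=\tfrac1{24}E_2U'^2-\tfrac16U.\tag{2.3}$$

## 3 The master stack

Assume that $\pi$ has a section $o$. Fix $H,L\in N$ with $H$ ample, $L\cdot H$ odd, and $L\cdot H>2K\cdot H$. Degrees are taken with respect to $H$. We consider torsion-free sheaves $E$ of rank two on the fibers, together with an isomorphism $\det E\cong L$. Their discriminant is $\Delta=4c_2(E)-L^2$, and their Euler characteristic is
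$$\chi_\Delta=2\chi+\tfrac14\big((L-K)^2-K^2-\Delta\big).\tag{3.1}$$
A rank one subsheaf $G\subset E$ is *destabilizing* if $2\deg G>L\cdot H$. There is at most one saturated destabilizing subsheaf.

Let $\mathbb M_\Delta$ be the derived stack over $S$ of pairs $(E,s)$, with $s\in H^0(E)$, such that no destabilizing subsheaf contains $s$. The locus $s=0$ is the stack $M_\Delta$ of stable sheaves with its usual derived structure. We define
$$D_\Delta(w^jz)=\mathrm{pr}_*\big(z\cap[M_{\Delta-4j}]^{\rm vir}\big)\in\mathrm{CH}^*(S).$$
This class does not change if we add an element of $2N$ to $L$. We use this to define it for every $L$ of odd degree.

**3.1 Properness.**

**Proposition 3.1.** *The stack $\mathbb M_\Delta$ is a quasi-smooth Deligne–Mumford stack, proper over $S$.*

*Proof.* If $s\ne0$, let $G_s$ be the saturation of $\mathcal O\cdot s$. The defining condition says that $2\deg G_s<L\cdot H$. Since $\deg G_s\ge0$, every rank one subsheaf of $E$ has degree at most $L\cdot H$. The family of sheaves is therefore bounded [La]. The condition is open by Grothendieck's lemma and the properness of Quot schemes [HL].

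*Tangent complex.* The relative tangent complex is the cone of $R\mathrm{Hom}(E,E)_0\to R\Gamma(E)$, where the subscript denotes the trace-free part. If $s\neq 0$, a trace-free endomorphism that kills $s$ factors through a map $E/G_s\to G_s$. This map vanishes for reasons of degree. So the stabilizers are trivial if $s\ne0$, and they equal $\{\pm1\}$ if $s=0$.

The cohomology in degree $2$ is dual to the kernel of
$$\mathrm{Hom}(E,\omega)\to\mathrm{Hom}(E,E\otimes\omega)/H^0(\omega),\qquad\psi\mapsto s\otimes\psi,$$
where $\omega$ is the canonical bundle. If $s\ne0$ this map is injective, since a map of rank one is not a scalar. If $s=0$ its source vanishes by stability, since $L\cdot H>2K\cdot H$. This proves quasi-smoothness.

*Separatedness.* Let $R$ be a complete discrete valuation ring over $S$ with uniformizer $\varpi$, and let a pair be given over its generic point. By Langton [Lg], flat extensions of the sheaf with torsion-free special fiber correspond to lattices over the local ring of $X_R$ at the generic point of the special fiber.

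Suppose that $E$ and $E'$ are distinct extensions in $\mathbb M_\Delta$. Their lattices have the same determinant, so their elementary divisors are $\varpi^{\pm i}$ with $i>0$. Multiplication by $\varpi^i$ induces maps $\varphi\colon E_0\to E_0'$ and $\varphi'\colon E_0'\to E_0$ between the special fibers. Both have rank one and kill $s$, and $\varphi'\varphi=0$. So neither kernel is destabilizing. Then $2\deg\operatorname{im}\varphi>L\cdot H$, which contradicts $\operatorname{im}\varphi\subset\ker\varphi'$.

*Existence of limits.* Choose an extension $E^0$ that has determinant $L$ and contains $s$. If the special fiber of $E^j$ is unstable, let $G_j$ be its saturated destabilizing subsheaf, and put $E^{j+1}=\ker(E^j\to E^j_0/G_j)$. Over $R[\varpi^{1/2}]$, the sheaf $\varpi^{-j/2}E^j$ has determinant $L$. The order of $s$ in it is
$$d_j=\tfrac j2+\max\{i: s\in\varpi^iE^j\}.$$
We have $d_{j+1}=d_j+\frac12$ if the leading term of $s$ lies in $G_j$, and $d_{j+1}=d_j-\frac12$ otherwise.

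Stop as soon as $E^j_0$ is stable, or $d_j=0$ and the leading term of $s$ is not in $G_j$. Up to that point $d_j\ge0$, and at that point $(\varpi^{-j/2}E^j,s)$ is the required extension.

Suppose that we never stop. By the proof of [HL, Theorem 2.B.1], there is $j_0$ such that the sheaves $E^{j_0}/E^j$ form a compatible system of flat quotients over $R/\varpi^{j-j_0}$. They come from a flat quotient of $E^{j_0}$ whose kernel is destabilizing on the generic fiber. That kernel does not contain $s$. Hence $d_j\le\mathrm{const}-j/2$, a contradiction. ∎

**3.2 Localization.** Let $\mathrm{Div}_a$ be the derived moduli space of line bundles in the class $a$ with a nonzero section. It is quasi-smooth, of virtual dimension $\dim S+\frac12a\cdot(a-K)$. Let $\mathcal D$ be its universal divisor. For $\Delta\equiv-L^2\pmod4$ put
$$\xi=2a-L,\qquad n_a=\tfrac14(\Delta+\xi^2).$$

**Proposition 3.2.** *If $\chi_\Delta>2r$, then*
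$$D_\Delta\big(z(u^2-4w)^r\big)+\sum_{\xi\cdot H<0}C_a=0,$$
*where*
$$C_a=\operatorname{Res}_t\,\mathrm{pr}_*\left(t^{\chi_\Delta-1-2r}\,\frac{\mathrm{eu}(\mathcal R)\,[y^{n_a}]\langle zP^r\rangle}{\mathrm{eu}(R\pi_*\mathcal A_2(t))}\bigg|_{x=-t}\cap[\mathrm{Div}_a]^{\rm vir}\right)$$
*is formed with $B=\mathrm{Div}_a$ and $\mathcal A=\mathcal O(\mathcal D)$.*

*Proof.* Let $\mathbb G_m$ scale $s$, so that the universal section lies in $\mathcal E(t)$. One part of the fixed locus is $M_\Delta$. Its virtual normal bundle is $R\pi_*\mathcal E(t)$.

At a fixed point with $s\ne0$, the action lifts uniquely to $E$. It splits $E$ as $\mathcal I_1\oplus\mathcal I_2$ with $s\in H^0(\mathcal I_1)$. Stability says that the class $a$ of $\mathcal I_1$ satisfies $\xi\cdot H<0$. The derived moduli stack of torsion-free sheaves of rank one is the product of the derived Picard stack and the Hilbert scheme of points. So this part of the derived fixed locus is the zero locus of the tautological section of $\mathcal O(\mathcal D)^{[n_1]}$ on
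$$\mathrm{Div}_a\times_SX^{[n_1]}\times_SX^{[n_2]},\qquad n_1+n_2=n_a .$$
The universal sheaf is that of Section 2.1, with $\mathcal A=\mathcal O(\mathcal D)$ and $x=-t$. The virtual normal bundle is
$$-\sum_{i\ne j}R\mathcal Hom_\pi(\mathcal I_i,\mathcal I_j)+R\pi_*\mathcal I_2(t)=\mathcal N-\mathcal R+R\pi_*\mathcal A_2(t)-\mathcal A_2(t)^{[n_2]}.$$

Now push forward $t^{\chi_\Delta-1-2r}z\,[y^j]P^r$ from $[\mathbb M_{\Delta-4j}]^{\rm vir}$ to $S$, and sum over $j$. By Proposition 3.1 the result is a polynomial in $t$, so its residue vanishes. We evaluate it by virtual localization [AKLPR, Theorem D].

The split loci give the classes $C_a$. On $M_{\Delta-4j}$, the inverse Euler class of the normal bundle is $t^{-\chi_\Delta-j}(1+O(t^{-1}))$. By (2.2), these loci together give $D_\Delta(z(u^2-4w)^r)$. ∎

## 4 The wall formula

Take $B=\mathrm{Pic}_a$, and let $\mathcal A$ be a Poincaré bundle. We define
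$$\delta_{a,\Delta}(z)=\operatorname{Res}_x\,\mathrm{pr}_*\Big(\mathrm{eu}(\mathcal R)\,[w^{n_a}]\langle z\rangle^\circ\cap[\mathrm{Pic}_a]^{\rm vir}\Big).\tag{4.1}$$
Changing the Poincaré bundle shifts $x$ by a nilpotent class and does not change the residue. The class (4.1) is also unchanged under $(L,a)\mapsto(L+2G,a+G)$ for $G\in N$. Exchanging $\mathcal A_1$ and $\mathcal A_2$ replaces $x$ by $-x$, so
$$\delta_{L-a,\Delta}=-\delta_{a,\Delta}.\tag{4.2}$$

*Proof of Theorem C.* Put $d_0=\dim S+h^1$. Let $r$ satisfy
$$8(r-\dim S)+K^2>\frac{(K\cdot H)^2}{H^2},\qquad r\ge\chi-\tfrac18K^2+2d_0 .\tag{4.3}$$
Fix $\Delta$, and let $\mathcal W$ be the range of summation in the theorem.

*Step 1: The set $\mathcal W$ is finite.* Write $H=cF+F'$ with $c>0$ and $F'^2=0$. For $a\in\mathcal W$ we have $\xi\cdot F\ge1$ and $\xi\cdot F'<-c$. The Hodge index theorem gives
$$-\Delta\le\xi^2\le\frac{2(\xi\cdot F)(\xi\cdot F')}{F\cdot F'}.$$
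So $\xi\cdot F$, $\xi\cdot F'$, and $\xi^2$ are bounded. Then $\xi\cdot H$ and $\xi\cdot K$ are bounded too, and only finitely many Hilbert polynomials occur.

*Step 2: Twisting.* Since $K\cdot F$ is even and $F\cdot N=\mathbb Z$, we can add an element of $2N$ to $L$ to arrange that
$$(L-K)\cdot F=1 .$$
Next add $2jF$ to $L$. By (3.1) this increases $\chi_\Delta$ by $j$. It also increases $L\cdot H$, and it does not change the classes $\xi$. For large $j$, Proposition 3.2 applies, we have $(L-K)\cdot H>0$, and $a\cdot H>K\cdot H$ for all $a\in\mathcal W$. It remains to compute the classes $C_a$.

*Step 3: If $C_a\ne0$, then $a\in\mathcal W$.* We have $\xi\cdot H<0$ and $n_a\ge0$, and $\mathrm{Div}_a$ is not empty. By Proposition 2.3 for $J_+$, the integrand of $C_a$ has Chow degree at least $r$. The virtual dimension of $\mathrm{Div}_a$ must therefore be at least $r$. By (4.3),
$$(2a-K)^2=4a\cdot(a-K)+K^2>\frac{(K\cdot H)^2}{H^2}.$$
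The Hodge index theorem gives $|(2a-K)\cdot H|>|K\cdot H|$. Since $a\cdot H\ge0$, the class $2a-K$ lies in the positive cone. So the even integer $(2a-K)\cdot F$ is positive, and
$$\xi\cdot F=(2a-K)\cdot F-1>0 .$$

*Step 4: If $a\in\mathcal W$, then $C_a=-\delta_{a,\Delta}(z(u^2-4w)^r)$.* Let $\mathcal A$ be a Poincaré bundle over $\mathrm{Pic}_a$. Since $a\cdot H>K\cdot H$, the complex $R\pi_*\mathcal A$ is represented by vector bundles $V_0\to V_1$. Then $\mathrm{Div}_a$ is the derived zero locus in $\mathbb P(V_0)$ of a section of $V_1\otimes\mathcal O(1)$, and $\mathcal O(\mathcal D)=\mathcal A\otimes\mathcal O(1)$.

Write $\zeta$ for the hyperplane class. A series $f(\zeta)$ pushes forward to $\operatorname{Res}_\zeta\, f(\zeta)/\mathrm{eu}(R\pi_*\mathcal A(\zeta))$. With $x=\zeta-t$ we obtain
$$C_a=\operatorname{Res}_t\operatorname{Res}_{\zeta=0}\,\mathrm{pr}_*\big(\Omega\cap[\mathrm{Pic}_a]^{\rm vir}\big),\qquad\Omega=\frac{t^{\chi_\Delta-1-2r}\,\mathrm{eu}(\mathcal R)\,[y^{n_a}]\langle zP^r\rangle}{\mathrm{eu}(R\pi_*\mathcal A_1(t))\,\mathrm{eu}(R\pi_*\mathcal A_2(t))}.$$
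We may discard classes of Chow degree greater than $d_0$. Then $\Omega$ is a rational function whose denominator is a product of powers of $x$, $t+x$, and $t-x$.

We claim that there is no pole at $t=x$. Put $a'=L-a$. Then
$$(2a'-K)\cdot F=1-\xi\cdot F\le0,\qquad(2a'-K)\cdot H=(L-K)\cdot H-\xi\cdot H>0 .$$
So $(2a'-K)^2\le0$, and hence $\chi(a')\le\chi-\frac18K^2$. The denominator produces a pole of order at most $\chi(a')+d_0$. By Proposition 2.3 for $J_-$, the numerator vanishes to order at least $r-d_0$. The claim follows from (4.3).

Thus $\Omega$ is a Laurent polynomial in $x$ and $\zeta=t+x$. On a monomial $x^i\zeta^j$, the operation $\operatorname{Res}_t\operatorname{Res}_{\zeta=0}$ gives $-1$ if $i=j=-1$, and $0$ otherwise. Expanding at $t=\infty$ and applying $\operatorname{Res}_x\operatorname{Res}_t$ gives $1$ if $i=j=-1$, and $0$ otherwise.

Finally, $\chi_\Delta=\chi(a)+\chi(a')-n_a$. So (2.2) shows that the expansion at $t=\infty$ is
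$$\Omega=t^{-1}\,\mathrm{eu}(\mathcal R)\,[w^{n_a}]\langle z(u^2-4w)^r\rangle^\circ+O(t^{-2}).$$
This proves Step 4, and with it the theorem. ∎

## 5 Application to modularity

In Sections 5.1 and 5.2 we make the assumptions of Lemma 1.1. We take
$$L=e,\qquad F_1=\ell-e,\qquad F_2=\ell+e .$$
Theorem C applies to both $F_1$ and $F_2$. Subtracting the two formulas and using (4.2), we obtain
$$\sum_{\xi\cdot F_1>0>\xi\cdot F_2}\delta_{a,\Delta}\big(z(u^2-4w)^r\big)=0\tag{5.1}$$
for all $\Delta$ and $z$, where $r$ is large and fixed.

**5.1 Evaluation of the wall terms.** We apply (5.1) after base change to $A=\mathrm{Pic}^0$. Let $\mathcal P$ be the Poincaré bundle on $X\times_SA$, normalized along $o$, and put $\beta_1=c_1(H)c_1(\mathcal P)$. For $\beta\in N\otimes\mathbb Q$ and $j\ge0$, take
$$z=\mathfrak u[\beta_1]^{2h^1}\exp(\mathfrak u[\beta])\,u^j .$$
Push forward from $A$ to $S$, keep the part of codimension $p_g$, and sum over $\Delta$. By homogeneity, only one $\Delta$ contributes in each degree in $\beta$.

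**Lemma 5.1.** *There is a constant $c\ne0$, independent of $a$, $j$, and $\beta$, such that the term of $a$ in (5.1) becomes*
$$c\,(-1)^{(\xi^2+\xi\cdot K)/2}\,[a]\,\operatorname{Res}_x\Big(U^j(U^2-4)^r\,q^{-\xi^2/8}\exp\big(\tfrac12U'\,\xi\cdot\beta+\Gamma\beta^2\big)\,U'^{\,2\chi+2h^1}\theta_{01}^\sigma\Big).$$

*Proof.* The virtual class of $A\times_S\mathrm{Pic}_a$ is the pullback of that of $a$ along a smooth proper map of relative dimension $2h^1$. The part of codimension $p_g$ is therefore $[a]$ times an intersection number on a geometric fiber. We compute this number in étale cohomology, and we carry out the sum over $\Delta$ by setting $w=1$.

Over a geometric fiber, let $X_0$ be the surface and $A_0$, $\mathrm{Pic}_{a,0}$ the fibers of $A$, $\mathrm{Pic}_a$. With a normalized Poincaré bundle we have
$$\alpha=x+\tfrac12\xi+\alpha_1,\qquad\alpha_1\in H^1(X_0)\otimes H^1(\mathrm{Pic}_{a,0}),\qquad\beta_1\in H^3(X_0)\otimes H^1(A_0).$$
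Apply the limit of Proposition 2.1 to the class $\beta+\eta[o]+\eta_1\beta_1$. For reasons of degree on $X_0$, the only terms in the exponent that involve $\eta$ or $\eta_1$ are
$$\eta\,U\qquad\text{and}\qquad\eta_1U'\,\pi_*(\beta_1\alpha_1).$$
The class $\pi_*(\beta_1\alpha_1)$ represents the pairing on $H^1(X_0)$ given by $H$, which is nondegenerate by hard Lefschetz. So its $2h^1$-th power is a nonzero class of top degree on $A_0\times\mathrm{Pic}_{a,0}$. Its degree does not depend on $a$ or on the fiber.

The insertion $\mathfrak u[\beta_1]^{2h^1}$ thus contributes a nonzero constant times $U'^{\,2h^1}$, and we may set $\alpha_1=0$ everywhere else. The rest of the exponent is
$$\tfrac18\xi^2\,\mathcal F_0^{\circ\prime\prime}+\tfrac12U'\,\xi\cdot\beta+\Gamma\beta^2+c_2\mathcal F_2+\sigma\mathcal F_3 .$$
By Riemann–Roch, the part of Chow degree zero of $\mathrm{eu}(\mathcal R)$ is
$$(-1)^{\chi+(\xi^2+\xi\cdot K)/2}(2x)^{\xi^2+2\chi}.$$
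The definition of $q$ and (2.3) now give the formula. ∎

**5.2 Genus one.** Let $N'$ be the orthogonal complement of $\ell$ and $e$ in $N$. It is negative definite, and $N'^\vee/N'=N^\vee/N$. Let $K'$ be the projection of $K$ to $N'$. Fix a linear functional $\lambda$ on $\mathrm{CH}^{p_g}(S)$. For $\mathsf z\in N'\otimes\mathbb C$, consider the formal series
$$\Phi(\tau,\mathsf z)=\sum_{b}(-1)^{b\cdot K}\lambda([b])\,q^{-b^2/2}\,\mathbf e(b\cdot\mathsf z),$$
where $b$ runs through the components of $\mathrm{NS}$ orthogonal to $\ell$ and $e$. Put
$$\gamma=\mathsf S\mathsf T^{-1}\mathsf S^{-1},\qquad\text{so that}\qquad \gamma\tau=\frac{\tau}{\tau+1}.$$

**Proposition 5.2.** *The Taylor coefficients of $\Phi$ in $\mathsf z$ converge on the upper half plane. For a constant $c_1$ we have, as power series in $\mathsf z$,*
$$\Phi\Big(\gamma\tau,\frac{\mathsf z}{\tau+1}\Big)=c_1\,(\tau+1)^{b_2/2-1}\exp\Big(\frac{-\pi i\,\mathsf z^2}{\tau+1}\Big)\,\Phi(\tau,\mathsf z).$$

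*Proof.* Take $\beta\in N'\otimes\mathbb Q$. Every $\xi$ in (5.1) can be written uniquely as $m_1\ell+m_2e+2b$, with $m_1$ even, $m_2$ odd, and $b$ as above. Translation by $N$ gives $[a]=[b]$.

Put $k_1=m_2+m_1$ and $k_2=m_2-m_1$. The summation condition in (5.1) says that $k_1,k_2>0$. These are odd integers with $k_1\equiv k_2\pmod4$, and all such pairs occur. We have $\xi^2=-k_1k_2+4b^2$, and
$$(-1)^{(\xi^2+\xi\cdot K)/2}=-(-1)^{(k_1-1)/2}(-1)^{b\cdot K}.$$
Jacobi's two-square theorem gives
$$\sum_{k_1,k_2}(-1)^{(k_1-1)/2}q^{k_1k_2/8}=\tfrac12\theta_{00}\theta_{10}=\frac1{U'} .$$
Since $2\chi+2h^1=2p_g+2$, relation (5.1) and Lemma 5.1 yield
$$\operatorname{Res}_x\big(U^j(U^2-4)^r\,G(\beta)\,U'\big)=0\quad\text{for all }j\ge0,\tag{5.2}$$
where
$$G(\beta)=\exp(\Gamma\beta^2)\,U'^{\,2p_g}\,\theta_{01}^\sigma\,\Phi\Big(\tau,\frac{U'\beta}{2\pi i}\Big).$$

The series $G$ is even in $\beta$, because $[b]=[-b]$. So its Taylor coefficients lie in $\mathbb C((q^{1/4}))=\mathbb C((U^{-1}))$. For a series $g$ in this field, $\operatorname{Res}_x(gU')$ is twice the coefficient of $U^{-1}$ in $g$. Hence (5.2) says that every Taylor coefficient of $G$ lies in $(U^2-4)^{-r}\,\mathbb C[U]$.

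The functions $\theta_{00},\theta_{01},\theta_{10}$, and therefore $U'$ and $U^2-4$, have no zeros on the upper half plane. This proves convergence.

Up to the factor $(\tau+1)^{1/2}$, the matrix $\gamma$ exchanges $\theta_{00}$ and $\theta_{10}$, and it multiplies $\theta_{01}$ by a root of unity. So $U$ and $G(\beta)$ are invariant under $\gamma$, and $U'(\gamma\tau)=U'(\tau)/(\tau+1)$. For $2\pi i\,\mathsf z=U'\beta$, formula (2.3) gives
$$\Gamma\beta^2=-\tfrac16\pi^2E_2\,\mathsf z^2-\tfrac16U\beta^2 .$$
The stated law now follows from
$$E_2(\gamma\tau)=(\tau+1)^2E_2(\tau)+\tfrac{6}{\pi i}(\tau+1),\qquad 2p_g-\tfrac12\sigma=\tfrac12b_2-1 .\qquad∎$$

*Proof of Theorem A for $n=1$.* Let $f=(f_\mu)_\mu=\lambda(\Theta^{(1)}_N)$. Sorting the classes $b$ by their projection to $N'^\vee$ gives
$$\Phi=\sum_{\mu}f_\mu\,\vartheta_\mu,\qquad\vartheta_\mu(\tau,\mathsf z)=\sum_{\nu\in\mu+N'}(-1)^{\nu\cdot K'}q^{-\nu^2/2}\,\mathbf e(\nu\cdot\mathsf z).$$
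For each $\tau_0$, the functions $\vartheta_\mu(\tau_0,\cdot)$ are linearly independent. Apply Cramer's rule to finitely many Taylor coefficients. It writes each $f_\mu$ as a quotient of two series that converge for $|q|<1$, with a denominator that is nonzero at $\tau_0$. Since $\tau_0$ is arbitrary, $f$ converges on the upper half plane.

By Poisson summation, $\mathsf S$ maps $(\vartheta_\mu)_\mu$ to a multiple of the Fourier matrix applied to the series
$$\tilde\vartheta_\mu=\sum_{\nu\in\mu+K'/2+N'}q^{-\nu^2/2}\,\mathbf e(\nu\cdot\mathsf z).$$
The element $\mathsf T$ multiplies $\tilde\vartheta_\mu$ by $\mathbf e(-Q(\mu)-K'^2/8)$. Consequently $(\vartheta_\mu)_\mu$ transforms under $\gamma$ by a multiple of the complex conjugate of $\rho_N(\gamma)$. Its weight is $\frac12\operatorname{rk}N-1$, and its exponential factor is the one in Proposition 5.2.

Comparing with that proposition, we find that $f|_\kappa\gamma$ is a multiple of $\rho_N(\gamma)f$. We also have $f|_\kappa\mathsf T=\rho_N(\mathsf T)f$ by Section 1.2. The elements $\gamma$ and $\mathsf T$ generate $\mathrm{Mp}_2(\mathbb Z)$. So if $f\ne0$, it transforms by $\rho_N$ times a character that is trivial on $\mathsf T$. That character is trivial, since $\gamma$ is conjugate to $\mathsf T^{-1}$.

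The series $f$ has no negative exponents. Thus $f\in\mathrm M^{(1)}_\kappa(\rho_N)$ for every $\lambda$. Since this space is finite dimensional, the theorem follows. ∎

**5.3 Higher genus.** We return to a general family. We use the theorem of Bruinier–Raum [BR] in the following form. Consider a formal Fourier series of genus $n\ge2$, with weight in $\frac12\mathbb Z$ and with values in a representation of $\mathrm{Mp}_{2n}(\mathbb Z)$ of finite image. Suppose that its coefficients have the $\mathrm{GL}_n(\mathbb Z)$-symmetry of a modular form, and that its Fourier–Jacobi coefficients of cogenus $n-1$ are Jacobi forms. Then it is a Siegel modular form.

*Proof of Theorem A.* We verify these hypotheses for $\lambda(\Theta_N^{(n)})$, where $\lambda$ is a linear functional, following Zhang [Zh].

The symmetry follows from (1.2) and (1.3). Together with the congruences in Section 1.2, it gives the covariance of the Fourier–Jacobi coefficients under the Heisenberg group. The growth condition follows from $T\ge0$. It remains to check convergence and covariance under $\mathrm{Mp}_2(\mathbb Z)$. This group acts through $\rho_N$ on the first tensor factor of $\mathbb C[N^\vee/N]^{\otimes n}$.

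Fix the invariants of $(a_2,\dots,a_n)$. By de Jong's theorem, the virtual class of the corresponding part of $\mathrm{NS}^{n-1}$ is a rational combination of pushforwards of classes $[S']$. Here each $S'$ is a smooth connected quasi-projective variety, proper over $\mathrm{NS}^{n-1}$. After passing to further generically finite covers, we may assume that $a_2,\dots,a_n$ are represented by line bundles on $X\times_SS'$.

Virtual pullback commutes with proper pushforward. So each component of the Fourier–Jacobi coefficient is a finite combination of pushforwards of series of the form
$$\phi(\tau,z_2,\dots,z_n)=\sum_{a}[a]\,q^{(a_N^2-a^2)/2}\,\mathbf e\Big(-\sum_jz_j\,a\cdot a_j^\perp\Big)\,\mathfrak e_{a_N}.$$
Here $a_j^\perp=a_j-a_{j,N}$, and $a$ runs through the components of the Néron–Severi scheme over $S'$, modulo $N$.

Choose a lattice $M$ of line bundles on $X\times_SS'$ that spans the same rational space of numerical classes as the $a_j^\perp$. It is negative definite and orthogonal to $N$. It is even, since it is orthogonal to $K$. The genus one case applies to $N\oplus M$, and
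$$\phi=\sum_{\mu\in N^\vee/N}\ \sum_{\nu\in M^\vee}\Theta^{(1)}_{N\oplus M,(\mu,\nu)}(\tau)\,q^{-\nu^2/2}\,\mathbf e\Big(-\sum_jz_j\,\nu\cdot a_j^\perp\Big)\,\mathfrak e_\mu .$$
This is the contraction of a modular form of weight $\kappa-\frac12\operatorname{rk}M$ and type $\rho_N\otimes\rho_M$ with the Jacobi theta series of $M(-1)$. The latter has weight $\frac12\operatorname{rk}M$ and type $\rho_M^\vee$. So $\phi$ converges and transforms with weight $\kappa$, type $\rho_N$, and index $(-\frac12a_i^\perp\cdot a_j^\perp)_{i,j}$, as required.

Thus $\lambda(\Theta^{(n)}_N)$ is a Siegel modular form for every $\lambda$. The theorem follows because $\mathrm M_\kappa^{(n)}(\rho_N^{(n)})$ is finite dimensional. ∎

*Proof of Corollary B.* The first part is immediate from Theorem A.

For the second part, the assumption on torsion ensures that the numerically trivial part of $\mathrm{NS}$ is finite étale over $S$. By (1.1), the class $Z(0,0)$ is then a positive multiple of $c_{p_g}(\mathbb O)^n$.

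Let $\lambda$ be a functional that kills all $Z(T,\mu)$ with $T>0$. The components of $\lambda(\Theta_N^{(n)})$ are singular modular forms of weight $\kappa\ge n/2$. Such forms vanish [Fr], so $\lambda(Z(0,0))=0$. Hence $Z(0,0)$ lies in the span of the classes with $T>0$.

If $Z(0,0)\ne0$, one of the loci with $T>0$ is not empty. A point of it gives $n$ divisor classes on a fiber that are linearly independent modulo $N\otimes\mathbb Q$. ∎
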